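\documentclass[reqno,11pt]{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\newcommand{\C}{{\mathbf{C}}}
\newcommand{\R}{{\mathbf{R}}}
\newcommand{\Q}{{\mathbf{Q}}}
\newcommand{\Z}{{\mathbf{Z}}}
\newcommand{\HH}{{\mathbf{H}}}
\newcommand{\cA}{{\mathcal{A}}}
\newcommand{\cE}{{\mathcal{E}}}
\newcommand{\cF}{{\mathcal{F}}}
\renewcommand{\a}{\alpha}
\newcommand{\e}{\varepsilon}
\newcommand{\disc}{\operatorname{disc}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}

\begin{document}

\title{Equidistribution of small points for three classical heights}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the Galois orbits of elliptic curves whose Faltings height tends
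to the essential minimum equidistribute towards a single measure. The same is
proved for the Zhang--Zagier height, and for totally positive algebraic
integers of asymptotically minimal trace. These results are deduced from a
general alternative for heights on the projective line. The proof applies the
variational principle used by Berman and Boucksom for Fekete points to a
functional whose value is unknown.
\end{abstract}
\maketitle

\section{Introduction}

Let $\a$ be an algebraic number of degree $d_\a$. Denote by $c_\a>0$ the
leading coefficient of its minimal polynomial over $\Z$, by $\disc\a$ the
discriminant of that polynomial, and by $\delta_\a$ the uniform probability
measure on its complex roots. The \emph{Weil height} of $\a$ is
$$h_W(\a):=\frac{\log c_\a}{d_\a}+\int\log^+|z|\,d\delta_\a .$$
By a theorem of Bilu \cite{bi}, $\delta_{\a_i}$ converges to the Haar measure
of the unit circle whenever the $\a_i$ are distinct and $h_W(\a_i)\to0$. The
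analogue for abelian varieties is due to Szpiro, Ullmo and Zhang \cite{suz}.
Yuan \cite{yu} extended both results to the semipositive heights for which
Zhang's lower bound on the essential minimum is an equality.

Several classical heights lie outside this theory. They are of the form
\begin{equation}\label{eq:height}
h(\a):=\frac{\log c_\a}{d_\a}+\int g\,d\delta_\a ,
\end{equation}
where $\a$ ranges over a set $\cA$ of algebraic numbers, with the following
choices of $g$.
\begin{itemize}
\item \emph{The Faltings height.} Here $\cA=\overline\Q$ and
$$g(j(\tau))=-\log\left(|\Delta(\tau)|(\im\tau)^6\right),$$
where $j$ and $\Delta$ are the modular invariant and the modular discriminant
on the upper half-plane $\HH$. Up to an additive constant, $h(\a)$ is twelve
times the stable Faltings height of the elliptic curve with invariant $\a$
(see \cite{bmr}).
\item \emph{The Zhang--Zagier height} \cite{za}. Here $\cA=\overline\Q$ and
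$2g(z)=\log^+|z|+\log^+|1-z|$, so that $2h(\a)=h_W(\a)+h_W(1-\a)$.
\item \emph{The trace.} Here $\cA$ is the set of totally positive algebraic
integers and $g(x)=x$, so that $h(\a)=\operatorname{tr}(\a)/d_\a$.
\end{itemize}
The \emph{essential minimum} $\lambda=\lambda(g)$ is the supremum of the $m$
such that only finitely many $\a\in\cA$ have $h(\a)<m$. A sequence of distinct
$\a_i\in\cA$ is \emph{small} if $h(\a_i)\to\lambda$. The value of $\lambda$ is
unknown in all three cases. In the last one its determination is the
Schur--Siegel--Smyth trace problem (see \cite{sm,oss}). It has also been open,
as far as we know, whether small sequences have a limit distribution for any of
the three heights. This note answers that question.

\begin{thm}\label{thm:main}
Let $h$ be the Faltings height, the Zhang--Zagier height or the trace. Then
there is a probability measure $\mu_h$ on $\C$, of finite logarithmic energy,
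such that every small sequence $(\a_i)$ satisfies
$$\lim_{i\to\infty}\delta_{\a_i}=\mu_h$$
weakly. Moreover $\log|\disc\a_i|=o(d_{\a_i}^2)$.
\end{thm}

The proof goes through a more general statement, for which we need some
notation. We say that (\ref{eq:height}) is of \emph{type I} if
$\cA=\overline\Q$ and $g:\C\to\R$ has the following properties: it is invariant
under complex conjugation; for some $\theta\in(0,1]$ we have
$|g(z)-g(w)|\le C|z-w|^\theta$ whenever $|z-w|\le1$; and, as $z\to\infty$,
$g(z)/\log|z|$ tends to $1$ while $g(z)-\log|z|$ has a limit in
$[-\infty,\infty)$. We then put $\Sigma:=\C$. The first two heights above are
of type I. For the trace we put $\Sigma:=[0,\infty)$ and $\theta:=1/3$.

The letter $Q$ will always denote a non-constant irreducible polynomial in
$\Z[z]$, with degree $d_Q$, leading coefficient $c_Q>0$ and Mahler measure
$M(Q)$. For $a>0$ we set $\Lambda(a):=\log(2+1/a)$.

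\begin{thm}\label{thm:alt}
Let $h$ be a height of type I or the trace. Then at least one of the following
holds.
\begin{itemize}
\item[(a)] For every real $f\in C_c^\infty(\C)$ the function
$s\mapsto\lambda(g+sf)$ is differentiable at $0$, and the conclusions of
Theorem \ref{thm:main} hold for $h$.
\item[(b)] There is a subharmonic function $u$ on $\C$ such that
$u\le g-\lambda$ on $\Sigma$, with equality on a non-polar set, and whose Riesz
measure consists of a mass $a_Q\ge0$ at each root of each $Q$, where
\begin{equation}\label{eq:wiener}
\sum_{a_Q>0}\frac{d_Q}{\Lambda(a_Q)}<\infty .
\end{equation}
\end{itemize}
\end{thm}

Statement (a) can fail. For $g=\log\max(|z|,2)$, the roots of unity $\zeta$ and
the numbers $\zeta+\zeta^{-1}$ form small sequences with different limits, and
(b) holds with $u=0$.

Beyond Yuan's theorem, equidistribution was characterized for toric heights by
Burgos Gil, Philippon, Rivera-Letelier and Sombra \cite{bprs}, and proved on
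semiabelian varieties by K\"uhne \cite{ku}. The closest general result is the
criterion of Balla\"y and Sombra \cite{bs}, which contains both. It asks for
semipositive approximations of the height with a control on their inradii, and
we know of no verification of it for the heights above. For these, the main
recent progress is the duality between small points and auxiliary polynomials
\cite{sm,ba,qy,bmqs}, which we use as an input. In the trace problem, Orloski,
Sardari and Smith \cite{oss} showed that a relaxation with finitely many
polynomial constraints has a unique optimal measure.

Our starting point is the argument of Berman and Boucksom \cite{bb}, which has
its origin in \cite{suz} (see also \cite{ch,bs}). A height is affine in the
weight $g$, the heights of a small sequence touch the concave functional
$\lambda$ from above in the limit, and so equidistribution follows once
$\lambda$ is differentiable. In \cite{bb} the limiting functional is explicit,
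and here it is not. We bound it from below by parabolas built from the zeros of
almost optimal auxiliary polynomials, using an energy inequality in the manner
of Favre and Rivera-Letelier \cite{fr}. This succeeds unless the multiplicities
of these zeros decay as fast as in (\ref{eq:wiener}). In that case
$\partial u/\partial z$ is a series of the kind studied by Borel and Gonchar,
and it has a unique continuation property. We use this property, in the form
given by Fuglede \cite{f2}, to exclude (b) for the three heights.

\begin{rem}
The estimate on discriminants gives equidistribution at the finite places.
Indeed $\log|\disc\a|_p$ is the sum of the logarithms of the $p$-adic chordal
distances between the conjugates of $\a$. The proportion of conjugates of
$\a_i$ in any fixed ball of chordal radius $<1$ thus tends to $0$, which means
that the orbits converge to the Gauss point. On the other hand, our proof gives
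no explicit formula for $\mu_h$.
\end{rem}

\subsection{Proof of Theorem \ref{thm:alt}}

An \emph{auxiliary function} is a finite sum $u=\sum a_Q\log|Q|$ with
$a_Q\ge0$. In type I we also require $\sum a_Qd_Q\le1$. The duality theorem
mentioned above reads as follows.
\begin{equation}\label{eq:dual}
\text{For each $m<\lambda$ some auxiliary function satisfies $u\le g-m$ on $\Sigma$.}
\end{equation}
For the trace this is the theorem of Smith \cite{sm} that Smyth's method is
sharp. In type I, when $g-\log|z|$ has a finite limit, it is the equality of
the essential minimum and the asymptotic maximal slope of the corresponding
adelic metric on $\mathcal O(1)$. That equality is due to Balla\"y \cite{ba}
for subharmonic $g$, which is enough for Theorem \ref{thm:main}, and to Qu and
Yin \cite{qy} in general. If the limit is $-\infty$, apply the previous case to
$g_R:=\max(g,\log^+|z|-R)$, for which $\lambda(g_R)\ge\lambda$. Given
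$\eta\in(0,1)$, we have $(1-\eta)g_R\le g+C\eta$ for $R$ large, with $C$
independent of $\eta$. So $u\le g_R-m$ implies
$(1-\eta)u\le g-(1-\eta)m+C\eta$, and (\ref{eq:dual}) follows.

Fix auxiliary functions
$$u_n=\sum a_{n,Q}\log|Q|\le g-m_n\quad\text{on }\Sigma,\qquad m_n\to\lambda .$$
From now on $C$ denotes constants independent of $n$. The potential
$\int\log|x-\zeta|\,d\nu_0(x)$ of the equilibrium measure $\nu_0$ of
$[0,12]\subset\Sigma$ is at least $\log3$ everywhere and grows like
$\log|\zeta|$. Hence $\int\log|Q|\,d\nu_0\ge(d_Q+\log M(Q))/C$, and therefore
\begin{equation}\label{eq:size}
\sum_Q a_{n,Q}\left(d_Q+\log M(Q)\right)\le C .
\end{equation}
Passing to a subsequence, we assume that $a_{n,Q}\to a_Q$ for each $Q$. We also
have
\begin{equation}\label{eq:holder}
u_n(w)\le g(z)-m_n+Cr^\theta\qquad(z\in\Sigma,\ |w-z|\le r\le1).
\end{equation}
This is clear in type I. For the trace, apply the Bernstein--Walsh inequality
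on the segment $[z,z+r^{1/3}]$, whose Green function is $O(r^{1/3})$ at $w$,
and use (\ref{eq:size}).

\medskip\noindent\emph{Limits of algebraic numbers.}
We call $(\mu,\beta,H)$ a \emph{limit} if there are distinct $\a_i\in\cA$ with
$$\delta_{\a_i}\to\mu,\qquad h_W(\a_i)\to\beta+\int\log^+|z|\,d\mu,\qquad
h(\a_i)\to H<\infty .$$
Since $g\ge\frac12\log^+|z|-C$, a bound on $h$ gives a bound on $h_W$. Thus
every sequence of distinct elements of bounded height has a subsequence that
defines a limit. Here $\mu$ is a probability measure on $\Sigma$ with a finite
logarithmic moment, $\beta\ge0$, $H\ge\lambda$, and $d_{\a_i}\to\infty$ by
Northcott's theorem.

Write $I(\mu,\nu):=\iint\log|z-w|\,d\mu\,d\nu$. The kernel
$k(z,w):=\log|z-w|-\log^+|z|-\log^+|w|$ is bounded above, and
$$\log|\disc\a|=2d_\a(d_\a-1)h_W(\a)+\sum_{z\ne w}k(z,w),$$
the sum being over pairs of conjugates of $\a$. Truncating $k$ from below and
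passing to the limit, we get
\begin{equation}\label{eq:disc}
0\le\limsup_{i\to\infty}\frac{\log|\disc\a_i|}{d_{\a_i}^2}\le
\cE:=I(\mu,\mu)+2\beta .
\end{equation}
In particular $\mu$ has finite energy, so it does not charge polar sets.

For $0<r\le1$ let
$$\log_r|Q|(z):=\log c_Q+\sum_{Q(\zeta)=0}\log\max(|z-\zeta|,r)$$
be the mean of $\log|Q|$ on the circle of center $z$ and radius $r$. As
$\log_r|Q|-d_Q\log^+|z|$ is bounded and continuous, we have
$$\ell(Q,r):=\beta d_Q+\int\log_r|Q|\,d\mu
=\lim_{i\to\infty}\left(d_Q\frac{\log c_{\a_i}}{d_{\a_i}}
+\int\log_r|Q|\,d\delta_{\a_i}\right).$$
This number is non-negative, because $\log_r|Q|\ge\log|Q|$ and the resultant of
$Q$ with the minimal polynomial of $\a_i$ is eventually a non-zero integer. Now
average (\ref{eq:holder}) over $|w-z|=r$ and integrate against $\delta_{\a_i}$.
Since either $\sum a_{n,Q}d_Q\le1$ or $c_{\a_i}=1$, we obtain
\begin{equation}\label{eq:basic}
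\sum_Qa_{n,Q}\,\ell(Q,r)\le H-m_n+Cr^\theta .
\end{equation}
Keeping one term and letting $n\to\infty$ gives
\begin{equation}\label{eq:basic1}
a_Q\,\ell(Q,r)\le H-\lambda+Cr^\theta .
\end{equation}
The constant $C$ does not depend on the limit considered.

For real $f\in C_c^\infty(\C)$ put $\|f\|^2:=\frac1{2\pi}\int|\nabla f|^2$.

\begin{lem}\label{lem:energy}
Let $b_Q>0$ and $r_Q\in(0,1]$ be given for finitely many $Q$, with
$\sum b_Qd_Q=1$. Let $\nu$ be the probability measure that spreads a mass $b_Q$
uniformly on the circle of radius $r_Q$ around each root of each $Q$. Then, for
every limit, every $f$ and every $t\in\R$,
\begin{equation}\label{eq:energy}
\cE+2t\int f\,d(\nu-\mu)-t^2\|f\|^2\le
2\sum_Q b_Q\,\ell(Q,r_Q)+\sum_Q b_Q^2d_Q\log\frac1{r_Q}.
\end{equation}
\end{lem}

\begin{proof}
With $\gamma:=\sum b_Q\log c_Q$ we have
$\sum b_Q\ell(Q,r_Q)=\beta+\gamma+I(\mu,\nu)$. Expand $I(\nu,\nu)+2\gamma$ as a
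quadratic form in the $b_Q$. By the submean inequality, the coefficient of
$b_Qb_{Q'}$ is at least $\log|\operatorname{Res}(Q,Q')|\ge0$ if $Q\neq Q'$, and
at least $\log|\disc Q|+d_Q\log r_Q\ge d_Q\log r_Q$ if $Q=Q'$. Setting
$\sigma:=\nu-\mu$, we find that
$$\cE-I(\sigma,\sigma)=2\sum b_Q\ell(Q,r_Q)-\left(I(\nu,\nu)+2\gamma\right)$$
is at most the right-hand side of (\ref{eq:energy}). The form $I$ is
non-positive on signed measures of total mass zero with finite energy and
finite logarithmic moment (\cite[Lemma I.1.8]{st} and truncation). Applied to
$\sigma+t\,\Delta f/2\pi$, this gives
$2t\int f\,d\sigma-t^2\|f\|^2\le-I(\sigma,\sigma)$.
\end{proof}

\noindent\emph{The variational argument.} Consider the following condition.
\begin{itemize}
\item[$(*)$] For each $\e>0$ there are $A>0$ and data $(b_Q,r_Q)$ such that,
for every limit, the right-hand side of (\ref{eq:energy}) is at most
$2A(H-\lambda)+\e$.
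\end{itemize}
We claim that $(*)$ implies (a). Fix $f$. The function
$G(s):=\lambda(g+sf)$ is finite and concave, and for each $s$ it equals
$H+s\int f\,d\mu$ for some limit. Taking $t=As$ in (\ref{eq:energy}) and using
$\cE\ge0$, we obtain
$$G(s)\ge G(0)+s\int f\,d\nu-\frac{A\|f\|^2s^2}2-\frac{\e}{2A}.$$
Add these inequalities for $s$ and $-s$, where $s=\sqrt\e/A$. By concavity,
$$0\ge G'(0^+)-G'(0^-)\ge\frac{G(s)+G(-s)-2G(0)}{s}\ge-\sqrt\e\,(1+\|f\|^2).$$
Hence $G$ is differentiable at $0$.

Now let $(\a_i)$ be small. The affine functions
$G_i(s):=h(\a_i)+s\int f\,d\delta_{\a_i}$ satisfy $\liminf G_i\ge G$ and
$G_i(0)\to G(0)$. By \cite[Lemma 1.3]{bb}, these two properties and the
differentiability of $G$ at $0$ imply $G_i'(0)\to G'(0)$, that is,
$$\int f\,d\delta_{\a_i}\to G'(0).$$
So all limits with $H=\lambda$ have the same measure $\mu=\mu_h$. Taking $t=0$
in (\ref{eq:energy}) shows that they have $\cE=0$, and (\ref{eq:disc}) gives
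the estimate on discriminants. This proves the claim. It remains to show that
$(*)$ or (b) holds. There are three cases.

\medskip\noindent
\emph{Case 1: $\sum_Q|a_{n,Q}-a_Q|\,d_Q$ does not tend to $0$.}
Since $\sum a_Qd_Q<\infty$, there is $\vartheta>0$ such that
$$\limsup_{n\to\infty}\sum_{Q\notin\cF}a_{n,Q}d_Q\ge3\vartheta$$
for every finite set $\cF$. Given $d$, let $\cF$ consist of the $Q$ with
$d_Q\le d$ and $\log M(Q)\le T$. By (\ref{eq:size}), the other $Q$ of degree at
most $d$ contribute at most $Cd/T$ to this sum, which is less than $\vartheta$
for $T$ large. Therefore $B_n:=\sum_{d_Q>d}a_{n,Q}d_Q\ge\vartheta$ for
infinitely many $n$. For such an $n$ take $b_Q:=a_{n,Q}/B_n$ when $d_Q>d$, and
$r_Q:=r$. Then $b_Q\le1/d$. By (\ref{eq:basic}), the right-hand side of
(\ref{eq:energy}) is at most
$$\frac2\vartheta(H-\lambda)+\frac2\vartheta\left(\lambda-m_n+Cr^\theta\right)
+\frac1d\log\frac1r .$$
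Choosing first $r$, then $d$, then $n$, we get $(*)$.

\medskip\noindent
\emph{Case 2: the series (\ref{eq:wiener}) diverges.}
Let $B:=\sum_{Q\in\cF}d_Q/\Lambda(a_Q)$ be a large partial sum. For $Q\in\cF$
take
$$b_Q:=\frac1{B\Lambda(a_Q)},\qquad r_Q:=e^{-2\Lambda(a_Q)/\theta},$$
so that $r_Q^\theta\le a_Q^2$. By (\ref{eq:basic1}), the right-hand side of
(\ref{eq:energy}) is at most
$$2(H-\lambda)\sum_{Q\in\cF}\frac{b_Q}{a_Q}+\frac{2C}{B\log2}\sum_Qa_Q
+\frac2{\theta B}.$$
As $B$ is arbitrarily large, $(*)$ holds again.

\medskip\noindent
\emph{Case 3: $\sum_Q|a_{n,Q}-a_Q|\,d_Q\to0$ and (\ref{eq:wiener}) holds.}
Put $\kappa_n:=\sum a_{n,Q}d_Q$ and $\kappa:=\sum a_Qd_Q=\lim\kappa_n$. By
(\ref{eq:size}) we have $u_n\le C+\kappa_n\log^+|z|$, and by Jensen's formula
the mean of $u_n$ on $\{|z|=R\}$ is at least $\kappa_n\log R$. A subsequence
thus converges in $L^1_{\rm loc}$ to a subharmonic function $u$, which is
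invariant under conjugation and has the Riesz measure described in (b). By
Hartogs' lemma $\limsup u_n\le u$ everywhere, and so
\begin{equation}\label{eq:growth}
u\le C+\kappa\log^+|z|,\qquad
\frac1{2\pi}\int_0^{2\pi}u(Re^{i\varphi})\,d\varphi\ge\kappa\log R\quad(R>0).
\end{equation}
From (\ref{eq:holder}) we get $u\le g-\lambda$ on $\Sigma$.

Take a limit with $H=\lambda$. The function $w_n:=g-m_n-u_n$ is non-negative
and lower semicontinuous on $\Sigma$. The bound on resultants gives
$\int w_n\,d\delta_{\a_i}\le h(\a_i)-m_n$ for $i$ large, whence
$\int w_n\,d\mu\le\lambda-m_n$. By Fatou's lemma
$\int(g-\lambda-u)\,d\mu=0$, that is,
\begin{equation}\label{eq:contact}
\supp\mu\subset\Gamma:=\{z\in\Sigma:\ u(z)=g(z)-\lambda\}.
\end{equation}
The closed set $\Gamma$ is therefore non-polar in every neighborhood of every
point of $\supp\mu$. This proves (b), and Theorem \ref{thm:alt}.\qed

\subsection{Proof of Theorem \ref{thm:main}}

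We show that Case 3 cannot occur for the three heights.

Recall that the \emph{fine topology} is the coarsest one in which subharmonic
functions are continuous. It is locally connected, and its connected open sets
are called fine domains. A function on a finely open set is \emph{finely
holomorphic} if each point has a compact fine neighborhood on which it is a
uniform limit of functions holomorphic near that compact set. We use the
following facts \cite{f1,f2,gl}.
\begin{itemize}
\item[(F1)] Finely holomorphic functions are finely continuous and have a
complex derivative in the fine topology. Their class is stable under
composition and under substitution in holomorphic functions of several
variables, and the chain rule holds.
\item[(F2)] A non-constant finely holomorphic function on a fine domain takes
each value at most countably often, and its inverse images of polar sets are
polar.
\item[(F3)] Removing a polar set from a fine domain, for instance from $\C$,
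leaves a fine domain. A compact connected subset of a finely open set lies in a
single fine component.
\end{itemize}

Let $u$ be subharmonic on an open set, with Riesz measure consisting of masses
$a_k>0$ at points $\zeta_k$, its \emph{poles}. We call $u$ a \emph{Borel
potential} if $\sum1/\Lambda(a_k)$ converges over the poles in any compact set.
The function in (b) is one. On a relatively compact disc $D$ we can write
\begin{equation}\label{eq:riesz}
u=\re\psi+\sum_{\zeta_k\in D}a_k\log|z-\zeta_k|,\qquad
F:=2\frac{\partial u}{\partial z}=\psi'+\sum_{\zeta_k\in D}\frac{a_k}{z-\zeta_k},
\end{equation}
with $\psi$ holomorphic. Note that $\sum a_k^c<\infty$ for all $c>0$. Choose a
summable sequence $b_k>0$ with $b_k\Lambda(a_k)\to\infty$, and set
$$v(z):=\sum_{\zeta_k\in D}b_k\log\frac{\operatorname{diam}D}{|z-\zeta_k|},
\qquad P:=\{v=\infty\},\qquad T_M:=\{v\le M\}.$$
The set $P$ is polar and contains the poles. The set $T_M$ is closed in $D$,
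and is a fine neighborhood of each point where $v<M$. On $T_M$ we have
$|z-\zeta_k|\ge c_Ma_k^{1/4}$ with $c_M>0$, so that $\sum a_k/|z-\zeta_k|^2$
converges uniformly there. This has the following consequence.
\begin{itemize}
\item[(B1)] $F$ is finely holomorphic on $D\setminus P$. The restrictions of
$u$ and $F$ to $T_M$ are locally Lipschitz and can be differentiated term by
term along $T_M$, with continuous derivatives.
\end{itemize}
Next fix $z_1\in D$. We have
$|z-\zeta_k|\ge\big||z-z_1|-|\zeta_k-z_1|\big|$. If $\varphi_k$ is the angle at
$z_1$ between $z$ and $\zeta_k$, we also have
$|z-\zeta_k|\ge\max(|z-z_1|,|\zeta_k-z_1|)\,|\sin\varphi_k|$. Integrating the
resulting bounds on $v$ over radii or directions, we obtain:
\begin{itemize}
\item[(B2)] Almost every circle in $D$ centered at $z_1$ lies in some $T_M$. If
$z_1$ is not a pole then, for almost every line through $z_1$, each compact
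segment of it in $D\setminus\{z_1\}$ lies in some $T_M$. If $z_1\notin P$, the
segment may contain $z_1$.
\end{itemize}

Assume now that we are in Case 3, and let $u$, $\mu$ and $\Gamma$ be as there.
Covering $\C$ by countably many discs, we see that $F$ is finely holomorphic
off a polar set, and $\overline{F(z)}=F(\bar z)$. A non-polar set meets some
$T_M$ in an uncountable set, and hence in a set with uncountably many
non-isolated points. An identity for $u$ on the non-polar set can be
differentiated at those points, by (B1).

\medskip\noindent\emph{The trace.}
Differentiating $u(x)=x-\lambda$ along $\Gamma\subset\R$, where $F$ is real, we
find that $F=1$ at uncountably many points. By (F2) and (F3), $F=1$ off a polar
set. Thus $u-\re z$ is constant, which contradicts (\ref{eq:growth}).

\medskip\noindent\emph{The Zhang--Zagier height.}
The function $g$ is harmonic off the circles $|z|=1$ and $|1-z|=1$. If $\Gamma$
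has a point off these circles, the maximum principle shows that it contains a
component of their complement, together with its boundary. So in any case
$\Gamma$ meets one of the circles in a non-polar set. Replacing $z$ by $1-z$ in
all the $u_n$ if necessary, we may assume that it is the unit circle. There are
then $\epsilon\in\{0,\frac12\}$ and a non-polar subset $E$ of that circle on
which
$$u=\epsilon\log|1-z|-\lambda .$$
Put $F_1:=F-\epsilon/(z-1)$. Differentiating along $E$ shows that $zF_1(z)$ is
real, that is $zF_1(z)=z^{-1}F_1(1/z)$, at uncountably many points of the
circle. By (F2) and (F3) this identity holds off a polar set. It says that
$$u(z)+u(1/z)=\epsilon\log\left|(1-z)(1-1/z)\right|+c$$
almost everywhere, for some constant $c$. Both sides are subharmonic on $\C^*$,
so they agree everywhere. On the unit circle this reads
$u=\epsilon\log|1-z|+c/2$, and evaluating on $E$ gives $c/2=-\lambda$. The mean
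of $u$ on the unit circle is thus $-\lambda$, and (\ref{eq:growth}) gives
$\lambda\le0$. But $\lambda>0$ by the theorem of Zhang and Zagier \cite{za}.

\medskip\noindent\emph{The Faltings height.}
Here we rely on the following local result, which is proved in the next
subsection.

\begin{prop}\label{prop:local}
Let $u$ be a Borel potential and $\phi$ a real-analytic function near
$z_0\in\C$, with $u\le\phi$ and $\Delta\phi(z_0)>0$. Assume that the set
$\{u=\phi\}$ is non-polar in every neighborhood of $z_0$. Then $u$ has no poles
in some neighborhood of $z_0$.
\end{prop}

We first show that only finitely many $a_Q$ are non-zero. Since
$g-\log|z|\to-\infty$, the second inequality in (\ref{eq:growth}) forces
$\kappa<1$. The first one then shows that $\Gamma$ is bounded, so $\supp\mu$ is
compact. On $\HH$ the function $u\circ j$ is a Borel potential, and
$g\circ j-\lambda$ is real-analytic with positive Laplacian. By
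(\ref{eq:contact}) and Proposition \ref{prop:local}, there is $r\in(0,1)$ such
that all poles of $u$ are at distance at least $2r$ from $\supp\mu$.

Let $a_Q>0$. Then $\ell(Q,r')$ is independent of $r'\le r$, so that
(\ref{eq:basic1}) with $H=\lambda$ gives $\ell(Q,r)=0$. Choose $f$ equal to $1$
on $\supp\mu$ and to $0$ at distance $\ge r$ from it. Apply Lemma
\ref{lem:energy} to the single polynomial $Q$, with $b_Q=1/d_Q$, $r_Q=r$ and
$t=-\|f\|^{-2}$. It yields
$$d_Q\le\|f\|^2\log(1/r).$$
Moreover $0=\ell(Q,r)\ge\log M(Q)-Cd_Q$, because $\supp\mu$ is compact. Only
finitely many $Q$ satisfy both bounds.

In view of (\ref{eq:growth}), $u$ is now the sum of a constant and of the
finite sum $\sum a_Q\log|Q|$. Hence $F$ is a rational function, and
$$E(\tau):=\frac{\Delta'(\tau)}{\Delta(\tau)}+F(j(\tau))\,j'(\tau)$$
is meromorphic on $\HH$. For
$\gamma=\left(\begin{smallmatrix}a&b\\c&d\end{smallmatrix}\right)\in SL_2(\Z)$
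it satisfies
\begin{equation}\label{eq:quasi}
E(\gamma\tau)=(c\tau+d)^2E(\tau)+12c(c\tau+d).
\end{equation}
At each point of $j^{-1}(\Gamma)$ the function $(g-u)\circ j$ is smooth and has
a minimum. The vanishing of its derivative reads $E(\tau)=12/(\bar\tau-\tau)$.
In other words, these points are fixed by the anti-meromorphic map
$$\sigma(\tau):=\overline{\tau+12/E(\tau)}$$
from $\HH$ to the Riemann sphere. By (\ref{eq:quasi}), $\sigma$ commutes with
$SL_2(\Z)$.

The open set $U:=\sigma^{-1}(\HH)$ is thus invariant under $SL_2(\Z)$. Let
$\Omega$ be a component of $U$ containing a non-isolated point of the
uncountable closed set $j^{-1}(\Gamma)$. The meromorphic function
$\sigma\circ\sigma$ on $\Omega$ is the identity, since its fixed points
accumulate. It follows that $\sigma(\Omega)\subset U$, and by connectedness
that $\sigma(\Omega)\subset\Omega$.

Suppose that $\Omega$ has a boundary point $\tau_0$ in $\HH$. Then
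$\sigma(\tau_0)\in\R\cup\{\infty\}$. In suitable local coordinates at $\tau_0$
and $\sigma(\tau_0)$, the map $\sigma$ is $z\mapsto\bar z^m$. So near $\tau_0$
the set $U$ is a union of $m$ sectors, each of which is mapped onto a half-disc
of $\HH$ centered at $\sigma(\tau_0)$. One of the sectors lies in $\Omega$, and
therefore so does the half-disc. But such a half-disc meets every orbit of
$SL_2(\Z)$. Hence $U=\HH=\Omega$, which is absurd.

We conclude that $\Omega=\HH$, so $\sigma$ is an antiholomorphic automorphism
of $\HH$. As it commutes with $\tau\mapsto\tau+1$, it fixes $\infty$, and
$\sigma(\tau)=-p\bar\tau+q$ with $p>0$. But then
$\sigma(\tau+1)=\sigma(\tau)-p\neq\sigma(\tau)+1$. This contradiction completes
the proof of Theorem \ref{thm:main}.\qed

\subsection{Proof of Proposition \ref{prop:local}}

The idea is to continue the Schwarz function of $\Gamma:=\{u=\phi\}$ to a small
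circle around $z_0$, and to compute a residue there. Note that $\Gamma$ is
closed, contains $z_0$, and contains no pole.

Take a small disc $D$ centered at $z_0$, and subtract the term $\re\psi$ of
(\ref{eq:riesz}) from both $u$ and $\phi$. Then $F=\sum a_k/(z-\zeta_k)$, and
$$F^*(y):=\overline{F(\bar y)}=\sum_k\frac{a_k}{y-\bar\zeta_k}$$
is finely holomorphic on $D^*\setminus P^*$, where a star on a set denotes its
complex conjugate. Write $2\phi(z)=G(z,\bar z)$, where $G(z,y)$ is holomorphic
near $(z_0,\bar z_0)$ and $G_{zy}\ne0$. If $z\in\Gamma\setminus P$, then by
(B1) and (B2) the function $\phi-u$ is differentiable at $z$ along almost every
line, and it has a minimum at $z$. Hence
\begin{equation}\label{eq:grad}
G_z(z,\bar z)=F(z),\qquad G_y(z,\bar z)=F^*(\bar z)\qquad
(z\in\Gamma\setminus P).
\end{equation}

\medskip\noindent\emph{Step 1: the poles stay away from $\Gamma$.}
Let $D_0$ be a much smaller closed disc centered at $z_0$, and let $\rho_k$ be
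the distance from $\zeta_k$ to $\Gamma\cap D_0$. For $z_1\in\Gamma\cap D_0$ and
$t$ small, Jensen's formula and the inequality $u\le\phi$ give
$$\sum_ka_k\log^+\frac t{|z_1-\zeta_k|}\le Ct^2 .$$
Taking $t=2|z_1-\zeta_k|$, we see that $a_k\le C\rho_k^2$ for all $k$. Let
$B_k$ be the open disc of center $\zeta_k$ and radius $r_k:=ca_k^{3/4}$, with
$c>0$ so small that $r_k\le\rho_k/2$ for all $k$. Then
\begin{equation}\label{eq:holes}
\sum_k\frac{a_k}{r_k}<\infty,\qquad\sum_k\frac{r_k}{\rho_k}<\infty .
\end{equation}
In particular $F$ is continuous on the set $T:=D_0\setminus\bigcup B_k$, which
contains $\Gamma\cap D_0$. Since $z_0$ is a limit of points of
$\Gamma\setminus P$, we get $p_0:=F(z_0)=G_z(z_0,\bar z_0)$.

By the implicit function theorem there is $\eta>0$ with the following
properties. For $|z-z_0|<\eta$ and $|p-p_0|<\eta$, the equation $G_z(z,y)=p$
has a unique solution $y=\Psi(z,p)\in D^*$ near $\bar z_0$. For all the values
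of $y$ so obtained, the function $G_y(\cdot,y)$ is injective on
$\{|z-z_0|<\eta\}$. Now
$$S(z):=\Psi(z,F(z))$$
is finely holomorphic on the finely open set
$$W:=\{z\notin P:\ |z-z_0|<\eta,\ |F(z)-p_0|<\eta\}.$$
Near $z_0$, the set $W$ contains $T\setminus P$, and $S(z)=\bar z$ on
$\Gamma\setminus P$ by (\ref{eq:grad}). Moreover $S(z)\to\bar z_0$ as $z\to z_0$
in $T\setminus P$.

\medskip\noindent\emph{Step 2: continuation.}
Let $C_t$ be the circle $|z-z_0|=t$. By (\ref{eq:holes}), the radii $t$ for
which $C_t$ meets some $B_k$ form a set of finite measure for $dt/t$. Call $t$
\emph{good} if $C_t$ lies in $T$ and in some $T_M$. By (B2), the good radii
have positive measure in every interval $(0,\e)$.

Seen from a point of $\Gamma\cap D_0$, the disc $B_k$ subtends an angle of at
most $\pi r_k/\rho_k$. Each $B_k$ is at a positive distance from $z_0$. We can
thus fix a small good radius $t_0$ such that the sum of these bounds, over the
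$B_k$ that meet the disc $\{|z-z_0|\le t_0\}$, is less than $\pi$. By (B2),
each point $z_1$ of $\Gamma$ inside $C_{t_0}$ is then joined to $C_{t_0}$, for
a set of directions of positive measure, by a segment in $T$ that meets $P$ at
most in $z_1$. By (F3), a single fine component $U$ of $W$ contains $C_{t_0}$,
the points of $\Gamma\setminus P$ inside it, these segments from $z_0$ (with
$z_0$ removed), and all the good circles $C_t$ with $t<t_0$.

The function $S$ is not constant on $U$. By (F2) and (F3), the set
$U':=U\setminus S^{-1}(P^*)$ is a fine domain, and $U\setminus U'$ is polar.
The identity
\begin{equation}\label{eq:schwarz}
G_y(z,S(z))=F^*(S(z))
\end{equation}
holds at uncountably many points of $U'$ by (\ref{eq:grad}). By (F1) and (F2)
it holds throughout $U'$. It shows that $S(z)$ determines $z$, so $S$ is
injective on $U'$. Differentiating it and using $G_{zy}\ne0$, we also see that
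$S'\ne0$ on $U'$.

\medskip\noindent\emph{Step 3: choice of a circle.}
A polar set has Hausdorff dimension zero. Hence $C_t\subset U'$ for almost
every good $t<t_0$. For the same reason we can fix a segment $J$ from $z_0$ to
$C_{t_0}$ such that $J\setminus\{z_0\}\subset U'$, each compact part of
$J\setminus\{z_0\}$ lying in some $T_M$. Pick $z_2\in J\setminus\{z_0\}$ with
$S(z_2)\ne\bar z_0$.

The function $\Theta(y):=\sum a_k/|y-\bar\zeta_k|$ is integrable on $D^*$. By
(B1), the injective map $S$ is locally Lipschitz on each $U'\cap T_M$, with
Jacobian $|S'|^2$ almost everywhere. The area formula therefore shows that
$\Theta(S)|S'|^2$ is integrable on the union of the good circles contained in
$U'$. On each of these circles $S'$ is continuous and does not vanish. So we
can choose a good $t<|z_2-z_0|$, with $C_t\subset U'$, such that
\begin{equation}\label{eq:choice}
\int_{C_t}\Theta(S)\,|S'|\,|dz|<\infty,\qquad
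\max_{C_t}|S-\bar z_0|<|S(z_2)-\bar z_0| .
\end{equation}

The image $S(C_t)$ is a regular $C^1$ Jordan curve, and $S(z_2)$ lies in its
exterior. Let $z_t$ be the point where $J$ crosses $C_t$. By injectivity, the
arc $S([z_t,z_2])$ meets the curve only at $S(z_t)$, so the rest of it lies in
the exterior. Since $S$ has a non-zero complex derivative at $z_t$ along
$J\cup C_t$, this arc leaves the curve at a right angle on its right-hand side.
Thus $S(C_t)$ is positively oriented, and its winding number $n_k$ around
$\bar\zeta_k$ is $0$ or $1$.

\medskip\noindent\emph{Step 4: the residue.}
Integrate the differential of $G(z,S(z))$ along $C_t$. By the definition of $S$
and by (\ref{eq:schwarz}),
$$0=\int_{C_t}F(z)\,dz+\int_{C_t}F^*(S(z))\,S'(z)\,dz
=2\pi i\Bigg(\sum_{|\zeta_k-z_0|<t}a_k+\sum_kn_ka_k\Bigg),$$
where termwise integration is justified by (\ref{eq:holes}) and
(\ref{eq:choice}). All the terms are non-negative, so there is no pole inside
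$C_t$.\qed

\end{document}
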